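\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\OS{\mathcal{OS}}
\def\OB{\mathcal{OB}}
\def\T{\mathcal{T}}
\def\I{\mathcal{I}}
\def\O{\mathcal{O}}
\def\Sym{\mathfrak{S}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\FF{\mathbb{F}}
\def\k{\Bbbk}
\def\unit{\mathbf{1}}
\def\a{\mathsf{a}}
\def\b{\mathsf{b}}
\def\la{\lambda}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Chains of tensor ideals]{Chains of tensor ideals in the oriented skein category, and the multilinear Specht problem}
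\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, at a root of unity, the oriented skein category can contain a chain of tensor ideals that is order isomorphic to the real line. The same happens for the oriented Brauer category over every field of positive characteristic. Over such a field we deduce that the ascending chain condition fails for two-sided ideals in the group algebra of the infinite symmetric group, and for $GL_\infty\times GL_\infty$-stable ideals in the coordinate ring of infinite matrices. We also deduce that there is a system of multilinear identities for associative algebras with no finite basis. Everything is derived from one family of antispherical Kazhdan-Lusztig polynomials of type $\widetilde A_3$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent{\bf 1.1.}
Let $\k$ be a field and $z,t\in\k^\times$. The {\em oriented skein category} $\OS(z,t)$ has words in $\uparrow$ and $\downarrow$ as its objects. Its morphisms are linear combinations of framed oriented tangles subject to three relations: a positive crossing minus a negative crossing is $z$ times the oriented smoothing, a positive curl is $t$, and an unknotted circle is $(t-t^{-1})/z$. Its degenerate version is the {\em oriented Brauer category} $\OB(\delta)$, in which crossings are symmetric and a circle is $\delta$. The additive Karoubi envelope of $\OB(\delta)$ is Deligne's category $\underline{\operatorname{Rep}}\,GL_\delta$.

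Brundan \cite{B} developed a highest weight theory for these categories. Writing $z=q-q^{-1}$, the most intricate case of his theory is the one in which $q$ is a root of unity and $t=\pm q^n$. Here we study the {\em tensor ideals} in that case, that is, the families of subspaces of the morphism spaces that are stable under composing and tensoring with arbitrary morphisms. They are the kernels of monoidal functors, so they record all the systems of identities that a dualizable object can satisfy.

In characteristic zero and away from roots of unity, the answer is as simple as it could be. The non-zero proper tensor ideals form at most one descending sequence, coming from general linear supergroups \cite{C}. In particular, each of them is finitely generated. Our main result shows how badly this breaks down.

\begin{theorem}\label{main}
Let $q\in\k^\times$ be a root of unity and $e$ be the order of $q^2$. Let $\mathcal C$ be one of the following:
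\begin{itemize}
\item[(1)] $\OS(q-q^{-1},q^4)$, where $\operatorname{char}\k=0$ and $e\geq5$, or $\operatorname{char}\k>0$ and $e\geq 2$;
\item[(2)] $\OB(4)$, where $\operatorname{char}\k>0$.
\end{itemize}
Then $\mathcal C$ has tensor ideals $\I_s\:(s\in\RR)$ such that $\I_s\subsetneq\I_{s'}$ whenever $s<s'$. All of them contain the kernel of the functor from $\mathcal C$ to representations of (quantum) $GL_4$.
\end{theorem}

So there are uncountably many tensor ideals, and some are not finitely generated. The standard module $\Delta(\varnothing)=\Hom_{\mathcal C}(-,\unit)$ attached in \cite{B} to the empty bipartition has the submodules $\I_s(-,\unit)$, hence it is a cyclic module that is not Noetherian.

\vspace{2mm}
\noindent{\bf 1.2.}
Theorem~\ref{main} comes from the following property of tilting modules.

\begin{theorem}\label{tilt}
Suppose that $\operatorname{char}\k=0$ and $q^2$ is a root of unity of order $e\geq5$. There are infinitely many pairwise non-isomorphic indecomposable tilting $U_q(\mathfrak{gl}_4)$-modules $T$ with $\dim\Hom(\unit,T)=1$.
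\end{theorem}

More precisely, we exhibit infinitely many elements $x$ of the affine Weyl group of type $\widetilde A_3$ whose antispherical Kazhdan-Lusztig polynomial $n_{1,x}$ is $v^3$. Then we show that infinitely many of the resulting invariants $\unit\to T$ are independent, in the sense that none of them lies in the tensor ideal generated by the others.

\vspace{2mm}
\noindent{\bf 1.3.}
Since $\End_{\OB(\delta)}(\uparrow^r)=\k\Sym_r$, Theorem~\ref{main} has consequences that make no mention of diagrams. Let $\Sym_\infty:=\bigcup_r\Sym_r$. In characteristic zero, Formanek and Lawrence \cite{FL} proved that $\k\Sym_\infty$ satisfies the ascending chain condition on two-sided ideals.

\begin{corollary}\label{group}
If $\operatorname{char}\k>0$, then $\k\Sym_\infty$ has a chain of two-sided ideals that is order isomorphic to $\RR$.
\end{corollary}

Next consider the ring $\k[x_{i,j}\:|\:i,j\geq1]$, with $GL_\infty\times GL_\infty$ acting by row and column operations. It is equivariantly Noetherian in characteristic zero (see \cite{NSS}), and topologically so in every characteristic by Draisma's theorem \cite{Dr}. Ganapathy \cite{Ga} found the first finitely generated $GL$-algebra that is not Noetherian, using skew-symmetric matrices in characteristic two.

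\begin{corollary}\label{ring}
Let $\k$ be an infinite field of any positive characteristic. Then $\k[x_{i,j}\:|\:i,j\geq1]$ has a chain of $GL_\infty\times GL_\infty$-stable ideals that is order isomorphic to $\RR$. These ideals contain the $5\times5$ minors, and their multilinear parts are already distinct. In particular, the twisted commutative algebra $\operatorname{Sym}(\k^\infty\otimes\k^\infty)$ is not Noetherian.
\end{corollary}

\vspace{2mm}
\noindent{\bf 1.4.}
A {\em T-ideal} is an ideal of the free associative algebra $\k\langle x_1,x_2,\dots\rangle$ that is stable under all endomorphisms. Specht's problem asks whether every T-ideal is generated by finitely many polynomials. Kemer \cite{K} proved that this is so in characteristic zero, where every T-ideal is generated by multilinear polynomials. Belov \cite{Be}, Grishin \cite{Gr} and Shchigolev \cite{Sh} gave counterexamples in positive characteristic, using identities that are not multilinear. To our knowledge, the problem has remained open for multilinear identities. We answer it negatively.

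\begin{theorem}\label{specht}
Let $\k$ be any field of positive characteristic. There are T-ideals $\Gamma_s\:(s\in\RR)$ of $\k\langle x_1,x_2,\dots\rangle$ such that $\Gamma_s\subsetneq\Gamma_{s'}$ whenever $s<s'$. Each is generated by multilinear polynomials and contains all multilinear identities of $4\times4$ matrices. Hence, there is a system of multilinear identities that is not equivalent to any finite system of identities, and the associative operad over $\k$ is not Noetherian.
\end{theorem}

\vspace{2mm}
\noindent{\bf 1.5.}
The description of tensor ideals in terms of the functor $\Hom(\unit,-)$ is due to Coulembier \cite{C}. Ostrik \cite{O} classified the thick ideals of objects in categories of quantum tilting modules. Ideals of morphisms in these categories are investigated by Coulembier, Etingof and Ostrik \cite{CEO}, which is the closest earlier work. The combinatorial precedent for Theorem~\ref{tilt} is Lusztig's discovery \cite{L2} that the $W$-graph of type $\widetilde B_2$ is not locally finite. For the applications above it is essential to have an example of type A in which one of the two group elements is the identity.

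The deformation argument in section~\ref{szero} uses the pairing behind Andersen's filtration \cite{A}. The device for removing traces in section~\ref{spi} is that of Razmyslov and Zubrilin; see \cite{KKR}.

The isomorphisms in \cite[\S2]{B} extend Theorem~\ref{main}(1) to $t=\pm q^{\pm4}$. We do not decide the ascending chain condition for the remaining values $t=\pm q^n$, or for $e\leq4$ in characteristic zero.

\vspace{2mm}
\noindent{\bf 1.6.}
Section~\ref{sconn} collects the facts we need about tensor ideals and base change. Theorem~\ref{tilt} is proved in section~\ref{skl}, and Theorem~\ref{main} and its corollaries in section~\ref{szero}. Section~\ref{spi} contains the proof of Theorem~\ref{specht}.

\section{Connection to quantum $GL_4$}\label{sconn}

We write $[n]$ for the symmetric quantum integer. By \cite[Theorem 1.2]{B}, the morphism spaces of $\OS(q-q^{-1},q^4)$ over $\QQ(q)$ have bases consisting of reduced tangles. Expressing a tangle in such a basis involves only $z$, $t^{\pm1}$ and the value $[4]$ of a circle. So the tangles span a $\ZZ[q,q^{-1}]$-form whose morphism spaces are free. For a commutative ring $R$ with a chosen unit $q$, let $\OS_R$ be the specialization of this form. Over a field, it is $\OS(q-q^{-1},q^4)$ if $q^2\neq1$, and it is $\OB(4)$ if $q=1$.

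Let $U_R$ be the specialization of the divided power form of $U_q(\mathfrak{gl}_4)$, and let $V$ be its natural module. The formulae in \cite[\S3]{B} define a monoidal functor $\Psi_R$ from $\OS_R$ to $U_R$-modules with $\uparrow\:\mapsto V$ and $\downarrow\:\mapsto V^*$. Set
$$
\T_R:=\OS_R/\ker\Psi_R,
$$
and let $\dot\T_R$ be its additive Karoubi envelope. Restriction is a bijection between the tensor ideals of $\dot\T_R$ and those of $\T_R$, and the latter are the tensor ideals of $\OS_R$ containing $\ker\Psi_R$.

Over any field, $\Psi$ is full \cite[Theorem 1.10, Remark 3.4]{B}. Moreover, the dimensions of the morphism spaces of $\T$ depend neither on the field nor on $q$. Indeed, tensor products of $V$ and $V^*$ are tilting modules, so these dimensions are determined by characters. We refer to \cite{Do,J} for standard facts about tilting modules.

\begin{lemma}\label{reduce}
Let $R$ be a discrete valuation ring with fraction field $K$ and residue field $k$, and let $q\in R^\times$.
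\begin{itemize}
\item[(1)] The morphism spaces of $\T_R$ are free of finite rank and consist of all $U_R$-module homomorphisms. Also $\T_R\otimes K=\T_K$ and $\T_R\otimes k=\T_k$.
\item[(2)] For a tensor ideal $\I$ of $\T_K$, let $\I_R:=\I\cap\T_R$ and let $\bar\I$ be the image of $\I_R$ in $\T_k$. Then $\bar\I$ is a tensor ideal and $\dim_k\bar\I(\a,\b)=\dim_K\I(\a,\b)$ for all words $\a,\b$. Hence $\I\subsetneq\I'$ implies $\bar\I\subsetneq\bar\I'$.
\end{itemize}
\end{lemma}

\begin{proof}
The module $\T_R(\a,\b)$ is a submodule of the free module $\Hom_R(\Psi\a,\Psi\b)$, and it spans $\T_K(\a,\b)$. The surjection $\T_R(\a,\b)\otimes k\to\T_k(\a,\b)$ is bijective by dimension. So $\T_R(\a,\b)$ is a direct summand of $\Hom_R(\Psi\a,\Psi\b)$. It has the same rank as the module of $U_R$-homomorphisms, hence the two are equal. This proves (1). Part (2) follows because $\I_R(\a,\b)$ is a direct summand of $\T_R(\a,\b)$.
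\end{proof}

If there are any tangles $\a\to\b$, then attaching cups, caps and crossings gives linear isomorphisms from $\Hom(\a,\b)$ to each of
\begin{equation}\label{bend}
\Hom(\unit,\b\otimes\a^*),\qquad\End(\uparrow^r),\qquad\Hom((\uparrow\downarrow)^r,\unit),
\end{equation}
where $2r$ is the total length of $\a$ and $\b$. Their inverses have the same form, so these isomorphisms respect every tensor ideal. The next lemma is a special case of the correspondence in \cite{C}.

\begin{lemma}\label{generate}
Let $\I$ be the tensor ideal of $\dot\T_\k$ generated by some morphisms $f_m:\unit\to T_m$. Then $\I(\unit,T)=\sum_m\Hom(T_m,T)\circ f_m$ for every object $T$.
\end{lemma}

\begin{proof}
The space $\I(\unit,T)$ is spanned by morphisms $\beta\circ(1_X\otimes f_m\otimes1_Y)\circ\alpha$ with $\alpha:\unit\to X\otimes Y$. By naturality of the braiding $\sigma:T_m\otimes X\to X\otimes T_m$, such a morphism equals $\beta\circ(\sigma\otimes1_Y)\circ(1_{T_m}\otimes\alpha)\circ f_m$.
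\end{proof}

\section{Kazhdan-Lusztig polynomials}\label{skl}

Let $Q:=\{\la\in\ZZ^4\:|\:\la_1+\cdots+\la_4=0\}$, and let $W:=\Sym_4\ltimes Q$ be the affine Weyl group. Let $W^f$ be the set of minimal length representatives for $\Sym_4\backslash W$. For dominant $\la\in Q$, denote the shortest and longest elements of $\Sym_4\la\Sym_4$ by $x_\la$ and $w_\la$.

Let $\mathcal H$ be the Hecke algebra of $W$ over $\ZZ[u,u^{-1}]$, with standard basis $\{H_w\}$, quadratic relation $(H_s+u)(H_s-u^{-1})=0$, and its usual bar involution. Put
$$
v:=-u^{-1},\qquad b:=\sum_{w\in\Sym_4}u^{6-\ell(w)}H_w.
$$
The quadratic relation has the same form in $v$ as in $u$. The element $b$ is bar-invariant, and $bH_s=H_sb=u^{-1}b=-vb$ for the simple reflections $s\in\Sym_4$. Thus, $b\mathcal H$ is the antispherical module of \cite{S1} for the parameter $v$. For $x\in W^f$, it contains a unique bar-invariant element
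$$
\sum_{y\in W^f}n_{y,x}(v)\,bH_y
$$
with $n_{x,x}=1$ and $n_{y,x}\in v\ZZ[v]$ for $y\neq x$.

We use Soergel's character formula \cite{S1,S2}; see also \cite{VV} for type A. Under the hypotheses of Theorem~\ref{tilt}, the indecomposable tilting modules $T(x\cdot0)\:(x\in W^f)$ are pairwise non-isomorphic, and the dual Weyl module $\nabla(y\cdot0)$ occurs $n_{y,x}(1)$ times in a good filtration of $T(x\cdot0)$. Here the dot action is at level $e$. In particular,
\begin{equation}\label{soergel}
\dim\Hom(\unit,T(x\cdot0))=n_{1,x}(1).
\end{equation}

We compute with symmetric Laurent polynomials in $m=3$ or $4$ variables. For dominant $\la\in\ZZ^m$, let $d(\la)$ be the number of pairs $i<j$ with $\la_i=\la_j$, and define
\begin{equation}\label{hl}
N_\la:=u^{-d(\la)}\sum_{w\in\Sym_m}w\Big(X^\la\prod_{i<j}\frac{X_i-u^2X_j}{X_i-X_j}\Big)=[\la]^!P_\la .
\end{equation}
Here $P_\la$ is the Hall-Littlewood polynomial with parameter $u^2$ \cite[III.2]{Mac}, and $[\la]^!$ is the product of the quantum factorials (in $u$) of the multiplicities of the entries of $\la$. We call a Laurent polynomial {\em bar-invariant} if it is unchanged by $u\mapsto u^{-1}$. We write $\equiv$ for congruence modulo $\bigoplus_\mu u^{-1}\ZZ[u^{-1}]N_\mu$.

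\begin{lemma}\label{satake}
For dominant $\la\in Q$, there is a unique bar-invariant $B_\la$ such that $B_\la\equiv N_\la$. The coefficient of $N_0$ in $B_\la$ is $n_{1,x_\la}(-u^{-1})$.
\end{lemma}

\begin{proof}
Suppose that $\sum_\mu c_\mu N_\mu\neq0$ is bar-invariant, and choose $\mu$ maximal in the dominance order with $c_\mu\neq0$. The coefficient of $X^\mu$ is $c_\mu[\mu]^!$. So $c_\mu$ is bar-invariant, and it cannot lie in $u^{-1}\ZZ[u^{-1}]$. This proves uniqueness.

For existence, let $M_\la:=\sum_{w\in\Sym_4\la\Sym_4}u^{\ell(w_\la)-\ell(w)}H_w$. By Lusztig's theorem \cite{L1}, the Kazhdan-Lusztig basis element indexed by $w_\la$ is $\sum_\mu K_{\la,\mu}(u^2)M_\mu$, where the $K_{\la,\mu}$ are the Kostka-Foulkes polynomials. Hence the linear map $M_\la\mapsto P_\la$ takes these basis elements to the Schur polynomials $s_\la$. It therefore commutes with the bar involutions.

The parabolic subgroup $\Sym_4\cap x_\la^{-1}\Sym_4x_\la$ has the same type as the stabilizer of $\la$. This gives $bH_{x_\la}b=[\la]^!M_\la$, so our map sends $bH_{x_\la}b$ to $N_\la$. Each $y\in W^f$ factors as $x_\mu w$ with $w\in\Sym_4$ and lengths adding, and then $bH_yb=u^{-\ell(w)}bH_{x_\mu}b$. The case $\mu=0$ occurs only for $y=1$. So the image of $\sum_yn_{y,x_\la}(-u^{-1})\,bH_yb$ has all the required properties.
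\end{proof}

Now work in the three variables $X_2,X_3,X_4$, with elementary symmetric polynomials $E_r$. For $j\in\ZZ$, let $\mu(j)\in\ZZ^3$ be the dominant weight with sum $j$ whose entries differ by at most one, and put $g_j:=N_{\mu(j)}$. Explicitly,
$$
g_0=[2][3],\qquad g_1=[2]E_1,\qquad g_2=[2]E_2,\qquad g_{j+3}=E_3g_j.
$$
In particular, every $g_j$ is bar-invariant.

\begin{lemma}\label{pieri}
For all $j\in\ZZ$, we have that
$$
u^{-2}E_1g_j\equiv g_{j+1},\qquad u^{-4}E_2g_j\equiv0,\qquad u^{-6}E_3g_j\equiv0.
$$
Moreover, every $N_\nu$ appearing in $E_rg_j$ satisfies $\nu_1\leq\mu(j)_1+1$.
\end{lemma}

\begin{proof}
Multiplying by a power of $E_3$, we may assume that $j\in\{0,1,2\}$. The case $r=3$ is clear. The Pieri rule \cite[III.3]{Mac} in three variables gives
\begin{gather*}
E_1^2=P_{(2,0,0)}+(1+u^2)E_2,\qquad E_1E_2=P_{(2,1,0)}+u^2[3]E_3,\\
E_2^2=P_{(2,2,0)}+(1+u^2)E_1E_3.
\end{gather*}
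Therefore
\begin{align*}
E_1g_0&=[3]g_1,&E_2g_0&=[3]g_2,\\
E_1g_1&=N_{(2,0,0)}+(1+u^2)g_2,&E_2g_1&=[2]N_{(2,1,0)}+u^2g_3,\\
E_1g_2&=[2]N_{(2,1,0)}+u^2g_3,&E_2g_2&=N_{(2,2,0)}+(1+u^2)g_4.
\end{align*}
All of the assertions can be read off from these six formulae.
\end{proof}

For $n\geq0$, let $\la(n):=(n,\mu(-n))\in Q$. For example,
$$
\la(1)=(1,0,0,-1),\qquad\la(2)=(2,0,-1,-1),\qquad\la(3)=(3,-1,-1,-1).
$$

\begin{theorem}\label{kl}
We have that $n_{1,x_{\la(n)}}=v^3$ for every $n\geq3$.
\end{theorem}

\begin{proof}
For $a\in\ZZ$ and a symmetric Laurent polynomial $g$ in $X_2,X_3,X_4$, set
$$
\Ind(a,g):=\sum_{i=1}^4(1\:i)\Big(X_1^a\,g\prod_{j>1}\frac{X_1-u^2X_j}{X_1-X_j}\Big).
$$
It is immediate from (\ref{hl}) that
\begin{equation}\label{ind}
\Ind(a,N_\nu)=N_{(a,\nu)}\quad\text{if }a>\nu_1,\qquad\qquad\Ind(0,g_0)=u^3N_0.
\end{equation}
For $n\geq3$, consider
\begin{align*}
Y_n&:=\sum_{r=0}^3(-u^{-2})^r\Ind(n-r,E_rg_{-n})\\
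&\phantom{:}=\sum_{i=1}^4(1\:i)\Big(X_1^n\,g_{-n}\prod_{j>1}\frac{(1-u^2X_j/X_1)(1-u^{-2}X_j/X_1)}{1-X_j/X_1}\Big).
\end{align*}
The second expression shows that $Y_n$ is bar-invariant.

Suppose that $n\geq4$. By Lemma~\ref{pieri}, every $N_\nu$ appearing in $E_rg_{-n}$ satisfies $\nu_1\leq1-\lfloor n/3\rfloor\leq0<n-r$. So the first formula in (\ref{ind}) applies to every term. We deduce that $Y_n$ does not involve $N_0$, and that
\begin{equation}\label{telescope}
Y_n\equiv N_{\la(n)}-N_{\la(n-1)}.
\end{equation}
When $n=3$, the term with $r=3$ needs the second formula in (\ref{ind}) instead, and we obtain
$$
Y_3=N_{\la(3)}-u^{-2}[3]N_{\la(2)}+u^{-4}[3]N_{\la(1)}-u^{-3}N_0.
$$
Thus (\ref{telescope}) holds for $n=3$ as well. By the uniqueness in Lemma~\ref{satake},
\begin{equation}\label{sum}
B_{\la(n)}=B_{\la(2)}+Y_3+Y_4+\cdots+Y_n.
\end{equation}

It remains to find $B_{\la(2)}$. Inverting the table of Kostka-Foulkes polynomials of degree four in \cite[III.6]{Mac} gives
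\begin{align*}
P_{31}&=s_{31}-u^2s_{22}-u^2s_{211}+(u^4+u^6)s_{1111},\\
P_{22}&=s_{22}-u^2s_{211}+u^6s_{1111}.
\end{align*}
It follows that
$$
N_{(3,1,0,0)}-u^{-1}N_{(2,2,0,0)}=[2]\big(P_{31}-(1+u^{-2})P_{22}\big)=[2]\big(s_{31}-[3]s_{22}+s_{211}\big),
$$
which is bar-invariant. Dividing by $X_1X_2X_3X_4$, we find that
$$
B_{\la(2)}=N_{\la(2)}-u^{-1}N_{(1,1,-1,-1)}.
$$
So only $Y_3$ contributes to the coefficient of $N_0$ in (\ref{sum}). That coefficient is $-u^{-3}=v^3$, and Lemma~\ref{satake} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tilt}]
By (\ref{soergel}) and Theorem~\ref{kl}, the modules $T_n:=T(x_{\la(n)}\cdot0)$ for $n\geq3$ have the required property.
\end{proof}

\begin{remark}
Rank four enters through the identity $u^{-2}[3]\equiv1$. In rank three the corresponding factor is $u^{-2}[2]\equiv0$, so there is no telescoping sum to carry the coefficient of $N_0$ out to infinity.
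\end{remark}

\section{Chains of ideals}\label{szero}

Let $K$ be a field of characteristic zero, and let $q\in K$ be such that $q^2$ has finite order $e\geq5$. The exterior powers of $V$ and $V^*$ are then summands of tensor powers, so $\dot\T_K$ is the category of all tilting $U_K$-modules. Let $T_n\:(n\geq3)$ be as in the proof of Theorem~\ref{tilt}, and choose $0\neq f_n:\unit\to T_n$.

\begin{lemma}\label{independent}
There is an infinite set $\mathcal N$ of integers $\geq3$ such that $\phi\circ f_m=0$ for all distinct $m,n\in\mathcal N$ and all $\phi:T_m\to T_n$.
\end{lemma}

\begin{proof}
Let $\O:=K[[\pi]]$ with quantum parameter $q+\pi$. By Lemma~\ref{reduce}(1) and lifting of idempotents, each $T\in\dot\T_K$ lifts to an object $\tilde T\in\dot\T_\O$. The morphism spaces between these lifts are free and reduce to the ones over $K$. Contravariant duality preserves characters, hence it fixes each $\tilde T$ up to isomorphism. Choosing such isomorphisms gives $\O$-linear bijections $\phi\mapsto\phi^\dagger$ from $\Hom(\tilde T,\tilde T')$ to $\Hom(\tilde T',\tilde T)$ which reverse composition.

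Lift $f_n$ to a generator $\tilde f_n$ of $\Hom(\unit,\tilde T_n)\cong\O$. Then $\tilde f_n^\dagger$ generates $\Hom(\tilde T_n,\unit)$. Let $a_n$ be the valuation of $\tilde f_n^\dagger\circ\tilde f_n\in\O$.

We first show that the $a_n$ are bounded. Let $\St$ be the Steinberg module, of highest weight $(e-1)(3,2,1,0)$. It is irreducible, tilting and injective \cite{APW,Do}. The quantum dimension $D\in\O$ of its lift is non-zero, by Weyl's dimension formula at the generic parameter $q+\pi$. Since $\St$ is injective, the monomorphism $1_{\St}\otimes f_n$ has a left inverse. Lift this to a morphism
$$
g:\widetilde\St\otimes\tilde T_n\to\widetilde\St.
$$
Then $g\circ(1\otimes\tilde f_n)$ is multiplication by some $c\in\O^\times$. Closing up the strand labelled by $\widetilde\St$ turns $g$ into a morphism $g':\tilde T_n\to\unit$ with $g'\circ\tilde f_n=cD$. As $g'$ is a multiple of $\tilde f_n^\dagger$, we see that $a_n$ is at most the valuation of $D$.

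Hence there is an infinite set $\mathcal N$ on which $a_n$ is constant. Take $m,n\in\mathcal N$ and $\phi:T_m\to T_n$ with $\phi\circ f_m\neq0$, and lift $\phi$ to $\tilde\phi$. We have that
$$
\tilde\phi\circ\tilde f_m=c_1\tilde f_n,\qquad\tilde\phi^\dagger\circ\tilde f_n=c_2\tilde f_m
$$
for some $c_1\in\O^\times$ and $c_2\in\O$. The scalar $\tilde f_n^\dagger\circ\tilde\phi\circ\tilde f_m$ equals $c_1\tilde f_n^\dagger\circ\tilde f_n$. Applying $\dagger$ to the second equation shows that it is also a unit multiple of $c_2\tilde f_m^\dagger\circ\tilde f_m$. Since $a_m=a_n<\infty$, it follows that $c_2$ is a unit.

So the reduction of $\tilde\phi^\dagger\circ\tilde\phi$ multiplies $f_m$ by a non-zero scalar, and it is not nilpotent. As $T_m$ is indecomposable, this reduction is an automorphism of $T_m$. Thus $T_m$ is a summand of $T_n$, which forces $m=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
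Suppose first that $\k=K$ has characteristic zero. Choose a bijection $\mathcal N\to\QQ,\:n\mapsto r_n$. For $s\in\RR$, let $\I_s$ be the tensor ideal generated by the $f_n$ with $n\in\mathcal N$ and $r_n<s$. By Lemmas~\ref{generate} and \ref{independent}, a morphism $f_n\:(n\in\mathcal N)$ belongs to $\I_s$ if and only if $r_n<s$. So these ideals are strictly increasing, as are their preimages in $\OS_K$.

Now suppose that $\k$ has characteristic $p>0$. Let $m$ be the order of $q$, taking $q=1$ in case (2). Let $\zeta$ be a primitive complex $(mp^4)$th root of unity, so that $\zeta^2$ has order at least five. Modulo $p$, the $(mp^4)$th cyclotomic polynomial is a power of the $m$th one. So there is a homomorphism $\ZZ[\zeta]\to\k$ with $\zeta\mapsto q$. The localization of $\ZZ[\zeta]$ at its kernel is a discrete valuation ring whose residue field is a subfield of $\k$. Apply Lemma~\ref{reduce}(2) to the chain already constructed over $\QQ(\zeta)$, then extend scalars to $\k$.
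\end{proof}

For the corollaries, let $\I_s$ be the ideals of $\OB(4)$ from Theorem~\ref{main}, and put $I_s(r):=\I_s(\uparrow^r,\uparrow^r)\subseteq\k\Sym_r$. Each $\I_s$ is proper, so $I_s(0)=0$. By (\ref{bend}), whenever $s<s'$ there is some $r\geq1$ with $I_s(r)\subsetneq I_{s'}(r)$.

\begin{proof}[Proof of Corollary~\ref{group}]
Embed $\k\Sym_r$ into $\k\Sym_{r+1}$ by $f\mapsto1_\uparrow\otimes f$. Then $J_s:=\bigcup_rI_s(r)$ is a two-sided ideal of $\k\Sym_\infty$. For $r\geq1$, we can recover $f$ from $1_\uparrow\otimes f$ by crossing the new strand with its neighbor and then closing it up. Hence $J_s\cap\k\Sym_r=I_s(r)$, and the $J_s$ are strictly increasing.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ring}]
Let $\mathfrak a_s$ be the ideal generated by the polynomials
$$
\sum_{\sigma\in\Sym_r}c_\sigma\prod_{i=1}^rx_{\alpha(\sigma(i)),\beta(i)}
$$
for all $r$, all $\sum_\sigma c_\sigma\sigma\in I_s(r)$, and all functions $\alpha,\beta:\{1,\dots,r\}\to\{1,2,\dots\}$. By multilinearity, the span of these polynomials is stable under row and column operations, hence so is $\mathfrak a_s$. It contains the $5\times5$ minors because $I_s(5)$ contains the antisymmetrizer.

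Identify the weight space of weight $(1^n;1^n)$ with $\k\Sym_n$ via $\sigma\mapsto\prod_ix_{\sigma(i),i}$. A generator times a monomial can have this weight only if $\alpha$ and $\beta$ are injective. The product is then a two-sided translate by permutations of an element of $1_{\uparrow^{n-r}}\otimes I_s(r)$. So this weight space of $\mathfrak a_s$ is exactly $I_s(n)$, and the $\mathfrak a_s$ are strictly increasing.

Finally, permuting columns moves this weight space to one whose row and column indices are disjoint. So the $\mathfrak a_s$ also have distinct multilinear parts for the diagonal action of $GL_\infty$. These multilinear parts are ideals in the twisted commutative algebra.
\end{proof}

\section{Multilinear identities}\label{spi}

Fix a prime $p$, and let $\T:=\T_{\FF_p}$ with $q=1$. This is the full subcategory of representations of the group scheme $GL_4$ on the tensor products of $V$ and $V^*$. Identify $A:=V\otimes V^*$ with the algebra of $4\times4$ matrices. By fullness, $\Hom(A^{\otimes r},\unit)$ is spanned by the {\em trace monomials}
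$$
\tr_\sigma(x_1,\dots,x_r):=\prod_{(i_1\cdots i_l)\text{ a cycle of }\sigma}\tr(x_{i_1}\cdots x_{i_l})\qquad(\sigma\in\Sym_r).
$$
Every multilinear polynomial in $\FF_p\langle x_1,\dots,x_n\rangle$ defines a morphism $A^{\otimes n}\to A$. We call the morphisms arising in this way {\em ordinary}.

For a tensor ideal $\I$ of $\T$, let $\mathcal P(\I)$ be the set of multilinear polynomials whose morphisms lie in $\I$. Multiplication $A\otimes A\to A$ is a morphism of $\T$. So $\mathcal P(\I)$ is closed under permuting variables, multiplying by a new variable, and replacing a variable by a product of two new ones. That is, $\mathcal P(\I)$ is an ideal of the associative operad. It contains the multilinear identities of $A$.

The T-ideal generated by $\mathcal P(\I)$ is spanned by the elements $w\,F(w_1,\dots,w_n)\,w'$ for $F\in\mathcal P(\I)$ and monomials $w,w',w_i$. These elements are multihomogeneous, so the multilinear part of this T-ideal is $\mathcal P(\I)$ itself. Our task is therefore to show that a suitable chain of tensor ideals is not collapsed by $\mathcal P$.

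\begin{lemma}\label{absorb}
There is a non-zero morphism $h:A^{\otimes38}\to A$ such that $f\otimes h$ is ordinary for all $r\geq0$ and all $f:A^{\otimes r}\to\unit$.
\end{lemma}

\begin{proof}
Consider the Capelli polynomial
$$
c:=\sum_{\sigma\in\Sym_{16}}\sgn(\sigma)\,z_0\,y_{\sigma(1)}\,z_1\,y_{\sigma(2)}\cdots y_{\sigma(16)}\,z_{16}.
$$
It is non-zero on $A$: take the $y_i$ to be the sixteen matrix units, and the $z_i$ to be matrix units that single out the term $\sigma=1$.

Let $c'$ be any multilinear function on $A$ that is alternating in $y_1,\dots,y_{16}$. The operator $y\mapsto ayb$ on the $16$-dimensional space $A$ has trace $\tr(a)\tr(b)$. Hence
$$
\sum_{i=1}^{16}c'(y_1,\dots,ay_ib,\dots,y_{16})=\tr(a)\tr(b)\,c'(y_1,\dots,y_{16}).
$$
Suppose that $c'$ is ordinary and that $a,b$ are words in distinct new variables. Then this identity shows that $\tr(a)\tr(b)\,c'$ is ordinary, and it is again alternating in the $y_i$. By induction, $\tr_\sigma\otimes\,c$ is ordinary whenever $\sigma$ has an even number of cycles.

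To correct the parity, we use that $\bigwedge^5V=0$. This gives
$$
\omega:=\sum_{\sigma\in\Sym_5\text{ even}}\tr_\sigma=\sum_{\sigma\in\Sym_5\text{ odd}}\tr_\sigma
$$
as morphisms $A^{\otimes5}\to\unit$. We have $\omega\neq0$, because the sum of the even permutations sends $v_1\otimes v_1\otimes v_2\otimes v_3\otimes v_4\in V^{\otimes5}$ to a sum of sixty distinct basis vectors. The numbers of cycles in the two expressions for $\omega$ have opposite parities. So every $\tr_\sigma\otimes\,\omega$ is a sum of trace monomials with an even number of cycles, and we can take $h:=\omega\otimes c$.
\end{proof}

The following use of Steinberg modules is standard; compare \cite{N}.

\begin{lemma}\label{idem}
Every non-zero tensor ideal of $\T$ contains a non-zero idempotent $\eps\in\End(V^{\otimes m})$ for some $m$.
\end{lemma}

\begin{proof}
By (\ref{bend}), the ideal contains a monomorphism $f:\unit\to T$. Let $C$ be its cokernel, and let $S$ be the Steinberg module of highest weight $\la:=(p^l-1)(3,2,1,0)$. Choose $l\geq1$ so large that $\la+\nu$ is dominant for every weight $\nu$ of $C^*$. By the tensor identity and Kempf's vanishing theorem, $S\otimes C^*$ has a good filtration. Since $S$ is a Weyl module,
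$$
\Ext^1(S\otimes C,S)=\Ext^1(S,S\otimes C^*)=0.
$$
So $1_S\otimes f$ has a left inverse. The partition $\la$ has distinct parts, hence it is $p$-regular, and the tilting module $S=T(\la)$ is a summand of $V^{\otimes|\la|}$; see \cite{Ma}. A projection onto this summand factors through $1_S\otimes f$, so it lies in the ideal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{specht}]
It suffices to treat $\k=\FF_p$, since strict inclusions of multilinear parts survive extension of scalars. Take $h$ as in Lemma~\ref{absorb}. By Lemma~\ref{idem}, the tensor ideal generated by $h$ contains a non-zero idempotent $\eps\in\End(P)$, where $P=V^{\otimes m}$. These choices depend only on $p$.

Now choose a root of unity $\zeta$ of $p$-power order such that the order $e$ of $\zeta^2$ satisfies $e>m+4$. Let $R:=\ZZ_p[\zeta]$ with $q:=\zeta$, and let $K$ be the fraction field of $R$. The residue field is $\FF_p$ and $\zeta$ reduces to $1$. So $\T_R$ reduces to $\T$, and $\eps$ lifts to a non-zero idempotent $\tilde\eps$ in $\T_R$. We claim that
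\begin{equation}\label{claim}
\I\subsetneq\I'\quad\Longrightarrow\quad\mathcal P(\bar\I)\subsetneq\mathcal P(\bar\I')
\end{equation}
for all tensor ideals $\I,\I'$ of $\T_K$.

Suppose that $\I\subseteq\I'$ and $\mathcal P(\bar\I)=\mathcal P(\bar\I')$. If $f\in\bar\I'(A^{\otimes r},\unit)$, then $f\otimes h$ is an ordinary morphism in $\bar\I'$, so it lies in $\bar\I$. By (\ref{bend}), it follows that $\theta\otimes h\in\bar\I$ for every $\theta\in\bar\I'$. The morphisms $\psi$ such that $\theta\otimes\psi\in\bar\I$ for all $\theta\in\bar\I'$ form a tensor ideal, so $\eps$ is one of them. In a rigid symmetric category, a composition $\alpha\circ\theta$ is obtained from $\alpha\otimes\theta$ by composing with a symmetry and taking a partial trace. Therefore
\begin{equation}\label{kill}
(\eps\otimes1_\b)\circ\theta\in\bar\I\qquad\text{for all }\theta\in\bar\I'(P\otimes\a,P\otimes\b).
\end{equation}

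Composition with $\tilde\eps\otimes1_\b$ is an idempotent operator on the free $R$-module
$$
\I'_R(P\otimes\a,P\otimes\b)\big/\I_R(P\otimes\a,P\otimes\b).
$$
By (\ref{kill}), this operator reduces to zero, so it is zero. Applying it to $1_P\otimes\phi$, we deduce that $\tilde\eps\otimes\phi\in\I$ for every $\phi\in\I'(\a,\b)$.

Since $e>m+4$, every dominant weight of $V^{\otimes m}$ lies in the open fundamental alcove. So, over $K$, the module $P$ is a direct sum of irreducible modules of non-zero quantum dimension. Let $\eps'=\eps'\circ\tilde\eps$ be a projection onto an irreducible summand of the image of $\tilde\eps$. Then $\eps'\otimes\phi\in\I$. Closing up the strands of $P$ shows that a non-zero multiple of $\phi$ lies in $\I$. Thus $\I=\I'$, proving (\ref{claim}).

To finish, let $\I_s\:(s\in\RR)$ be the chain in $\T_K$ given by Theorem~\ref{main}, and let $\Gamma_s$ be the T-ideal generated by $\mathcal P(\bar\I_s)$. By (\ref{claim}), the operadic ideals $\mathcal P(\bar\I_s)$ are strictly increasing. They are the multilinear parts of the $\Gamma_s$, so the $\Gamma_s$ are strictly increasing too. The T-ideal $\bigcup_s\Gamma_s$ is generated by multilinear polynomials. It is not generated by any finite set, since such a set would lie in a single $\Gamma_s$.
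\end{proof}

\begin{thebibliography}{APW}

\bibitem[A]{A} H. H. Andersen, Filtrations and tilting modules, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 30} (1997), 353--366.

\bibitem[APW]{APW} H. H. Andersen, P. Polo and K. Wen, Injective modules for quantum algebras, {\em Amer. J. Math.} {\bf 114} (1992), 571--604.

\bibitem[Be]{Be} A. Belov, Counterexamples to the Specht problem, {\em Sb. Math.} {\bf 191} (2000), 329--340.

\bibitem[B]{B} J. Brundan, Representations of the oriented skein category, arXiv preprint, 2017.

\bibitem[C]{C} K. Coulembier, Tensor ideals, Deligne categories and invariant theory, {\em Selecta Math.} {\bf 24} (2018), 4659--4710.

\bibitem[CEO]{CEO} K. Coulembier, P. Etingof and V. Ostrik, Tensor ideals of abelian type and quantum groups, arXiv preprint, 2025.

\bibitem[Do]{Do} S. Donkin, {\em The $q$-Schur Algebra}, Cambridge University Press, 1998.

\bibitem[Dr]{Dr} J. Draisma, Topological Noetherianity of polynomial functors, {\em J. Amer. Math. Soc.} {\bf 32} (2019), 691--707.

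\bibitem[FL]{FL} E. Formanek and J. Lawrence, The group algebra of the infinite symmetric group, {\em Israel J. Math.} {\bf 23} (1976), 325--331.

\bibitem[Ga]{Ga} K. Ganapathy, Non-noetherian GL-algebras in characteristic two, arXiv preprint, 2024.

\bibitem[Gr]{Gr} A. Grishin, Examples of T-spaces and T-ideals of characteristic 2 without the finite basis property, {\em Fundam. Prikl. Mat.} {\bf 5} (1999), 101--118.

\bibitem[J]{J} J. C. Jantzen, {\em Representations of Algebraic Groups}, second edition, AMS, 2003.

\bibitem[KKR]{KKR} A. Kanel-Belov, Y. Karasik and L. Rowen, {\em Computational Aspects of Polynomial Identities, Volume I: Kemer's Theorems}, second edition, CRC Press, 2016.

\bibitem[K]{K} A. Kemer, {\em Ideals of Identities of Associative Algebras}, AMS, 1991.

\bibitem[L1]{L1} G. Lusztig, Green polynomials and singularities of unipotent classes, {\em Adv. Math.} {\bf 42} (1981), 169--178.

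\bibitem[L2]{L2} G. Lusztig, Nonlocal finiteness of a $W$-graph, {\em Represent. Theory} {\bf 1} (1997), 25--30.

\bibitem[Mac]{Mac} I. G. Macdonald, {\em Symmetric Functions and Hall Polynomials}, second edition, Oxford University Press, 1995.

\bibitem[Ma]{Ma} O. Mathieu, Tilting modules and their applications, {\em Adv. Stud. Pure Math.} {\bf 26} (2000), 145--212.

\bibitem[NSS]{NSS} R. Nagpal, S. Sam and A. Snowden, Noetherianity of some degree two twisted commutative algebras, {\em Selecta Math.} {\bf 22} (2016), 913--937.

\bibitem[N]{N} J. Newton, Higher Verlinde categories of reductive groups, arXiv:2601.11084.

\bibitem[O]{O} V. Ostrik, Tensor ideals in the category of tilting modules, {\em Transform. Groups} {\bf 2} (1997), 279--287.

\bibitem[Sh]{Sh} V. Shchigolev, Examples of infinitely based T-ideals, {\em Fundam. Prikl. Mat.} {\bf 5} (1999), 307--312.

\bibitem[S1]{S1} W. Soergel, Kazhdan-Lusztig polynomials and a combinatoric for tilting modules, {\em Represent. Theory} {\bf 1} (1997), 83--114.

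\bibitem[S2]{S2} W. Soergel, Character formulas for tilting modules over Kac-Moody algebras, {\em Represent. Theory} {\bf 2} (1998), 432--448.

\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, On the decomposition matrices of the quantized Schur algebra, {\em Duke Math. J.} {\bf 100} (1999), 267--297.

\end{thebibliography}

\end{document}
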